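\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cR}{\mathcal R}
\newcommand{\av}[2]{\langle #1,#2\rangle}

\title[Timelike nonbranching in Lipschitz spacetimes]{Timelike nonbranching for Lipschitz spacetimes with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that timelike maximizing geodesics do not branch in a spacetime whose metric is locally Lipschitz and whose distributional Ricci curvature is bounded below in timelike directions. This holds in every dimension, for every timelike maximizer, and without causality assumptions.

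The proof rests on a weak-to-strong stability estimate for the geodesic equation. The $C^1$ distance between two maximizers is bounded by a power of the uniform distance between the metrics and the distance between the data at one interior time. The Christoffel symbols need not be close in any strong norm. Under a two-sided Ricci bound the estimate applies to all timelike geodesics, so these are determined by their initial velocity in every $C^1$ vacuum spacetime.
\end{abstract}

\maketitle

\section{Introduction}

Lipschitz Lorentzian metrics describe impulsive gravitational waves, thin shells and matched spacetimes. Their Ricci tensor is a well-defined distribution \cite{GT}, and their maximizing causal curves admit $C^{1,1}$ parametrizations \cite{LLS}. The force in the geodesic equation, however, is only bounded and measurable, and it need not be defined on the curve at all. Two geodesics may therefore agree for some time and then separate. Classical examples show that this happens even for $C^1$ metrics \cite{HW,SS}.

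In Riemannian geometry a lower Ricci bound excludes the branching of minimizing geodesics. Rajala and Sturm \cite{RS} proved this for almost every geodesic of an optimal transport in an $\mathsf{RCD}$ space. Deng \cite{Deng}, building on Colding and Naber \cite{CN}, proved it for every geodesic of an $\mathsf{RCD}(K,N)$ space. By work of Mondino and Ryborz \cite{MR}, these theorems apply to rough Riemannian metrics with distributional Ricci bounds. The arguments rely on the heat flow, which is not available in Lorentzian signature.

In the Lorentzian theory, nonbranching has instead been a hypothesis. It is assumed in much of the synthetic theory of Cavalletti and Mondino \cite{CM}, and in the $C^1$ Hawking--Penrose theorem of Kunzinger, Ohanyan, Schinnerl and Steinbauer \cite{KOSS}. Braun and Calisti \cite{BC} derived the timelike measure contraction property from a distributional Ricci bound for $C^1$ metrics, but needed $C^{1,1}$ metrics for the curvature-dimension condition and for uniqueness of optimal couplings. Braun and S\'alamo Candal \cite{BSC} extended the measure contraction property to Lipschitz metrics. They obtained the curvature-dimension condition under nonbranching assumptions, which they conjectured to hold at that regularity.

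We prove timelike nonbranching for Lipschitz metrics in its pointwise form, which implies the almost-everywhere forms used in optimal transport. We know of no earlier proof, even for $C^1$ metrics.

The analysis is local. Let $n\ge2$, let $g$ have signature $(-,+,\dots,+)$ on the ball $B_2\subset\R^n$, and write $|\cdot|$ for Euclidean norms. Put
\[
 \phi(x,u)=g_{\mu\nu}(x)u^\mu u^\nu .
\]
Throughout, $\nabla$ and $\partial_\mu$ act on $x$ with $u$ held fixed. The geodesic equation reads
\begin{equation}\label{eq:geo}
 \dot\gamma=u,\qquad p=g(\gamma)u,\qquad \dot p=\tfrac12\nabla\phi(\gamma,u),
\end{equation}
and the Ricci tensor is the distribution
\begin{equation}\label{eq:ric}
 \Ric_{\mu\nu}=\partial_\lambda\Gamma^\lambda_{\mu\nu}-\partial_\nu\Gamma^\lambda_{\lambda\mu}
 +\Gamma^\lambda_{\lambda\kappa}\Gamma^\kappa_{\mu\nu}
 -\Gamma^\lambda_{\nu\kappa}\Gamma^\kappa_{\lambda\mu}.
\end{equation}
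A \emph{timelike maximizer} is a future-directed Lipschitz causal curve on a compact interval whose length $\int\sqrt{-g(\dot\gamma,\dot\gamma)}\,dt$ is positive and is not exceeded by any other such curve with the same endpoints.

Fix $\Lambda\ge1$ and $T>0$. We consider metrics on $B_2$ and future-directed Lipschitz curves $\gamma:[-2T,2T]\to B_1$ with the natural bounds
\begin{equation}\label{eq:bounds}
 |g|,\ |g^{-1}|,\ \operatorname{Lip}(g)\le\Lambda,\qquad
 g(\dot\gamma,\dot\gamma)=-1,\quad|\dot\gamma|\le\Lambda\quad\text{a.e.}
\end{equation}
Such a pair $(g,\gamma)$ is \emph{admissible} if one of the following holds.
\begin{itemize}
\item[(A)] The curve is a maximizer in $B_2$, and $\Ric(u,u)\ge-\Lambda|u|^2$ in distributions on every open set on which the constant vector $u$ is timelike.
\item[(B)] The metric is $C^1$, the curve solves \eqref{eq:geo}, and $\Ric$ is a bounded function with $|\Ric|\le\Lambda$.
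\end{itemize}
Neither condition gives an a priori bound on a derivative of the force in \eqref{eq:geo}. Along a uniformly convergent sequence of such metrics, the forces in general converge only weakly.

\subsection{Geodesic stability via weak-coefficient continuity}

\begin{theorem}[Weak-to-strong stability of timelike geodesics]\label{thm:stab}
There are $C,\alpha>0$, depending only on $n,\Lambda,T$, with the following property. If $(g,\gamma)$ and $(\tilde g,\tilde\gamma)$ are admissible, then both curves are $C^{1,1}$ and
\begin{equation}\label{eq:stab}
 \|\gamma-\tilde\gamma\|_{C^1([-T,T])}\le
 C\Big(|\gamma(0)-\tilde\gamma(0)|+|\dot\gamma(0)-\dot{\tilde\gamma}(0)|
 +\|g-\tilde g\|_{L^\infty(B_2)}\Big)^\alpha .
\end{equation}
In particular, if $(g_j,\gamma_j)$ are admissible, $g_j$ converges uniformly and $(\gamma_j(0),\dot\gamma_j(0))$ converges, then $\gamma_j$ converges in $C^1([-T,T])$.
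\end{theorem}

The form of this statement is modelled on Yu's weak-to-strong theorem for the one-dimensional Maxwell--Ohm system \cite{Yu}, which builds on the weak-control continuity of Ball, Marsden and Slemrod \cite{BMS}. There one cuts off the rough coefficient, uses only its time integrals against a frozen trajectory, and then removes the cutoff by a uniform tail estimate. Our treatment of the force in \eqref{eq:geo} is similar in outline.

In \cite{Yu} the stability constant is independent of the cutoff. Here, at cutoff scale $r$, it grows with $1/r$, and the curvature bound is what limits the growth to $r^{-Ct}$. The tail is $O(r^{1/2})$, so it wins for a short time of fixed length.

To obtain this bound we split the force, at each scale, into a derivative along the curve and a part controlled by $\Ric(\dot\gamma,\dot\gamma)$. The first part is integrated in time. This exploits the fact that a massive particle is slower than light, as Glassey and Strauss \cite{GS} and Bouchut, Golse and Pallard \cite{BGP} did for Vlasov--Maxwell, and as Jabin and Masmoudi \cite{JM} did for almost every trajectory in a rough electromagnetic field. Ellipticity attached to a timelike direction also underlies the splitting theorem of \cite{BGMOS}. The second part is controlled by an averaged form of Myers' second variation argument, close in spirit to the excess estimates of \cite{CN}. The final Gronwall argument is of Osgood type.

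\subsection{The nonbranching result}

Taking $\tilde g=g$ in case (A) gives the main result, Theorem~\ref{thm:main}. The estimate concerns individual curves, so no exceptional set is discarded. Since it is local, global hyperbolicity is not needed. Results that assume timelike nonbranching, such as those on optimal maps in \cite{CM} and on the curvature-dimension condition in \cite{BSC}, no longer need that assumption for the spacetimes considered here. We neither use nor reprove them.

Case (B) concerns the initial value problem. Below $C^{1,1}$, uniqueness of geodesics was known for particular impulsive waves \cite{PSSS} and under regularity assumptions on the full Riemann tensor \cite{RT}. Corollary~\ref{cor:ivp} needs only a bounded Ricci tensor. It also shows that every massive test particle has a limiting trajectory along high-frequency sequences of vacuum metrics of the kind studied by Burnett \cite{Bur}, even when the limit metric is only Lipschitz.

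\subsection{Formulation and main theorem}

A \emph{Lipschitz spacetime} is a smooth manifold with a time-oriented, locally Lipschitz Lorentzian metric.

\begin{definition}\label{def:ric}
A Lipschitz spacetime has \emph{timelike Ricci curvature locally bounded below} if there is a continuous function $K$ such that
\[
 \Ric(X,X)\ge-K\,g(X,X)
\]
in distributions, for every smooth timelike vector field $X$ on an open set. The case $K=0$ is the strong energy condition.
\end{definition}

\begin{remark}[Regularity of maximizers]\label{rem:LLS}
We use one external result, due to Lange, Lytchak and S\"amann \cite{LLS}; see also \cite{GL}. In a Lipschitz spacetime, a maximizer of positive length has a $C^{1,1}$ parametrization with everywhere timelike tangent. Its proper-time parametrization is therefore $C^{1,1}$. We always use that parametrization.
\end{remark}

\begin{theorem}[Timelike nonbranching]\label{thm:main}
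Let $(M,g)$ be a Lipschitz spacetime of dimension $n\ge2$ with timelike Ricci curvature locally bounded below. Let $\gamma_1:I_1\to M$ and $\gamma_2:I_2\to M$ be timelike maximizers. If $\dot\gamma_1(t_0)=\dot\gamma_2(t_0)$ in $TM$ at an interior point $t_0$ of $I_1\cap I_2$, then $\gamma_1=\gamma_2$ on $I_1\cap I_2$.

In particular, timelike maximizers branch neither to the future nor to the past. Moreover, each proper subsegment of a timelike maximizer is the only maximizer between its endpoints.
\end{theorem}

\begin{corollary}[Bounded Ricci curvature]\label{cor:ivp}
Let $(M,g)$ be a Lipschitz spacetime with $\Ric\in L^\infty_{\rm loc}$, and let $v\in T_xM$ be a future unit timelike vector.
\begin{enumerate}
\item[(i)] If $g$ is $C^1$, the geodesic equation has exactly one maximal solution with initial velocity $v$.
\item[(ii)] In general, $g$ is near $x$ a uniform limit of smooth metrics $g_j$ with uniformly bounded Lipschitz constants and Ricci tensors. For any such sequence and any $g_j$-unit vectors $v_j\to v$, the $g_j$-geodesics with initial velocity $v_j$ converge in $C^1$ near $t=0$. The germ of the limit depends only on $g$ and $v$. It is the germ of every $g$-maximizer that has velocity $v$ at an interior point.
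\end{enumerate}
\end{corollary}

We make no claim about null maximizers, about metrics below Lipschitz regularity, or about abstract Lorentzian length spaces. In particular, the null part of the nonbranching hypothesis in \cite{KOSS} is not removed.

Section~\ref{sec:curv} derives the splitting of the force and a curvature estimate in tubes around a maximizer. Section~\ref{sec:stab} proves Theorem~\ref{thm:stab}. Section~\ref{sec:global} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:ivp}, and shows that maximality cannot be dropped under a one-sided bound.

\section{Curvature consequences and adapted averages}\label{sec:curv}

In this section and the next, all constants, including those in $O(\cdot)$, depend only on $n,\Lambda,T$. Constant vectors $u$ satisfy $|u|\le\Lambda$. Objects built from a second metric $\tilde g$ carry a tilde, and
\[
 \eps=\|g-\tilde g\|_{L^\infty(B_2)}.
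\]

The first lemma says that $\phi$ solves an elliptic equation, up to a derivative in the direction $u$. It requires no choice of gauge.

\begin{lemma}[Ricci identity]\label{lem:id}
Let $g$ satisfy \eqref{eq:bounds}. There are functions $b(x,u)$ and $q(x,u)$, polynomial in $u$ with coefficients bounded by $C$ in $L^\infty(B_2)$, such that for every constant vector $u$
\begin{equation}\label{eq:id}
 \dv\big((g^{-1}+2u\otimes u)\nabla\phi\big)=-2\Ric(u,u)+u\cdot\nabla b+q .
\end{equation}
For two metrics, each coefficient of $b-\tilde b$ has the form $f+\partial_\mu f^\mu$ with $\|f\|_\infty+\sum_\mu\|f^\mu\|_\infty\le C\eps$.
\end{lemma}

\begin{proof}
Put $w_\kappa=g_{\kappa\nu}u^\nu$. Then
$\Gamma^\lambda_{\mu\nu}u^\mu u^\nu=g^{\lambda\kappa}(u\cdot\nabla w_\kappa-\frac12\partial_\kappa\phi)$, so \eqref{eq:ric} gives
\[
 \Ric(u,u)=\partial_\lambda(g^{\lambda\kappa}\,u\cdot\nabla w_\kappa)
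 -\tfrac12\dv(g^{-1}\nabla\phi)-u\cdot\nabla(\Gamma^\lambda_{\lambda\mu}u^\mu)+O(1).
\]
For Lipschitz functions $A$ and $w$, mollifying $w$ shows that
\[
 \partial_\lambda(A\,\partial_\mu w)-\partial_\mu(A\,\partial_\lambda w)
 =\partial_\lambda A\,\partial_\mu w-\partial_\mu A\,\partial_\lambda w\in L^\infty .
\]
Hence the first term equals $u\cdot\nabla(g^{\lambda\kappa}\partial_\lambda w_\kappa)+O(1)$. Adding $2(u\cdot\nabla)^2\phi$ to $\dv(g^{-1}\nabla\phi)$ gives \eqref{eq:id} with
\[
 b=2g^{\lambda\kappa}\partial_\lambda w_\kappa-2\Gamma^\lambda_{\lambda\mu}u^\mu+2u\cdot\nabla\phi .
\]
The coefficients of $b$ are sums of terms of the forms $\partial g$ and $g^{-1}\partial g$. The last assertion follows from
\[
 g^{-1}\partial g-\tilde g^{-1}\partial\tilde g
 =(g^{-1}-\tilde g^{-1})\partial g-(\partial\tilde g^{-1})(g-\tilde g)
 +\partial\big(\tilde g^{-1}(g-\tilde g)\big).\qedhere
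\]
\end{proof}

Suppose that $\phi(z,u)=-1$. In a $g(z)$-orthonormal basis starting with $u$, the tensor $g^{-1}(z)+2u\otimes u$ is the identity. In coordinates it is thus positive definite and bounded, with determinant $|\det g(z)|^{-1}$. Its positive square root
\[
 \sigma(z,u)=\big(g^{-1}(z)+2u\otimes u\big)^{1/2}
\]
therefore lies in the convex set $\mathcal S$ of symmetric matrices with eigenvalues in $[\kappa^{-1},\kappa]$, for some $\kappa=\kappa(n,\Lambda)>1$. It is a Lipschitz function of $g^{-1}(z)$ and $u$.

Fix $s_1>0$ with $2\kappa s_1<\min\{\Lambda^{-3},1/4\}$. Then $u$ is timelike on $B_{2\kappa s_1}(z)$ whenever $z\in B_1$ and $\phi(z,u)=-1$. Under (A), it follows that $\Ric(u,u)+\Lambda^3$ is a nonnegative measure on that ball. Under (A) or (B) we may therefore define, using the total variation,
\begin{equation}\label{eq:R}
 \cR_s(z,u)=1+s^{-n}\,|\Ric(u,u)|\big(B_{2\kappa s}(z)\big),\qquad0<s\le s_1 .
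\end{equation}

For a distribution $f$, a smooth function $\vartheta$ supported in $\overline B_1$, and $x\in B_{3/2}$, $\sigma\in\mathcal S$, $0<s\le s_1$, write
\[
 \av f\vartheta_{x,s\sigma}=\int f(x+s\sigma y)\,\vartheta(y)\,dy .
\]
After a change of variables, all derivatives fall on the kernel. Hence
\begin{equation}\label{eq:kernel}
 \big|\nabla_x^i(s\partial_s)^j\nabla_\sigma^k\av f\vartheta_{x,s\sigma}\big|
 \le C_{i,j,k,\vartheta}\,s^{-i}\|f\|_\infty .
\end{equation}

Let $\rho$ be a smooth radial probability density that is positive exactly on $B_1$. Put $\theta(y)=\int_{|y|}^\infty t\rho(t)\,dt$. Then $\theta$ is smooth, is positive exactly on $B_1$, and satisfies $\nabla\theta=-y\rho$. The cutoff metric and cutoff force are
\[
 \phi_s(x,\sigma,u)=\av{\phi(\cdot,u)}\rho_{x,s\sigma},\qquad F_s=\tfrac12\nabla_x\phi_s ,
\]
where $x,\sigma,u$ are independent variables. Integrating by parts in $y$ gives
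\begin{equation}\label{eq:scale}
 \partial_s\phi_s=s\,\av{\sigma^2:\nabla^2\phi}\theta_{x,s\sigma}.
\end{equation}
Since $\nabla_x\av f\theta_{x,s\sigma}=-(s\sigma)^{-1}\av f{\nabla\theta}_{x,s\sigma}$, we obtain the splitting
\begin{equation}\label{eq:split}
 \partial_sF_s=u\cdot\nabla_xG_s+E_s,
\end{equation}
where
\[
 G_s=-\tfrac12\sigma^{-1}\av b{\nabla\theta}_{x,s\sigma},\qquad
 E_s=-\tfrac12\sigma^{-1}\av{\sigma^2:\nabla^2\phi-u\cdot\nabla b}{\nabla\theta}_{x,s\sigma}.
\]
By \eqref{eq:kernel} and Lemma~\ref{lem:id}, for $i,k\le2$,
\begin{gather}
 \big|\nabla_x^i\nabla_{\sigma,u}^k(F_s,\,G_s,\,sE_s)\big|\le Cs^{-i},\label{eq:rough}\\
 |F_s-\tilde F_s|\le C\eps/s,\qquad|E_s-\tilde E_s|\le C\eps/s^2 .\label{eq:weak}
\end{gather}
In \eqref{eq:weak} both metrics are evaluated at the same $(x,\sigma,u)$. This is the sense in which the coefficient enters only weakly at a fixed cutoff.

When $\sigma$ is adapted to $u$, the bound on $E_s$ improves.

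\begin{lemma}[Adapted averages]\label{lem:adapted}
Let $g$ be the metric of an admissible pair. Let $z\in B_1$, $\phi(z,u)=-1$, $\sigma=\sigma(z,u)$ and $|x-z|\le s\le s_1$. If $\vartheta$ is $\theta$ or one of its derivatives of order at most two, then
\begin{equation}\label{eq:frozen}
 \av{\sigma^2:\nabla^2\phi-u\cdot\nabla b}\vartheta_{x,s\sigma}
 =-2\av{\Ric(u,u)}\vartheta_{x,s\sigma}+O(1).
\end{equation}
Consequently,
\begin{equation}\label{eq:E}
 |E_s(x,\sigma,u)|+s|\nabla_xE_s(x,\sigma,u)|\le C\cR_s(z,u).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:id},
\[
 \sigma^2:\nabla^2\phi-u\cdot\nabla b
 =-2\Ric(u,u)+q+\dv\big((g^{-1}(z)-g^{-1})\nabla\phi\big).
\]
The kernel is supported in $B_{2\kappa s}(z)$. There the vector field in the last term is $O(s)$, so the average of its divergence is $O(1)$. This proves \eqref{eq:frozen}. For \eqref{eq:E}, apply \eqref{eq:frozen} to the first and second derivatives of $\theta$.
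\end{proof}

From now on, for an admissible pair, we write $u=\dot\gamma$, $p=g(\gamma)u$ and $\sigma=\sigma(\gamma,u)$. These are functions of $t$.

\begin{lemma}[Variations]\label{lem:var}
For an admissible pair, $u$, $p$ and $\sigma$ are Lipschitz with constant $C$. In case {\rm(A)} there is $c_0>0$ such that
\begin{equation}\label{eq:var}
 \int_{-2T}^{2T}\big\{\phi(\gamma+\xi,u)-\phi(\gamma,u)+2p\cdot\dot\xi\big\}\,dt
 \ge-C\|\xi\|_{H^1}^2
\end{equation}
whenever $\xi(\pm2T)=0$ and $\|\xi\|_{W^{1,\infty}}\le c_0$.
\end{lemma}

\begin{proof}
Assume (A), and write $\phi(\gamma+\xi,u+\dot\xi)=-1+h$. Then $|h|\le C(|\xi|+|\dot\xi|)$, and $h$ equals the integrand in \eqref{eq:var} up to $O(|\xi|^2+|\dot\xi|^2)$. For small $c_0$ we have $|h|\le1/2$, and $\gamma+\xi$ is a future-directed timelike curve in $B_2$. By maximality,
\[
 \int1\ \ge\ \int\sqrt{1-h}\ \ge\ \int\big(1-\tfrac12h-h^2\big).
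\]
Thus $\int h\ge-2\int h^2$, which proves \eqref{eq:var}.

Replace $\xi$ by $\pm\delta\xi$ and let $\delta\to0$. Since $\phi$ is Lipschitz, we get $|\int p\cdot\dot\xi|\le C\|\xi\|_{L^1}$, so $|\dot p|\le C$. In case (B) this bound follows from \eqref{eq:geo}. In both cases $u=g^{-1}(\gamma)p$ and $\sigma$ are then Lipschitz.
\end{proof}

For a general curve, \eqref{eq:bounds} only gives $\cR_s\le C/s$. Along a maximizer this loss disappears after integration in time. To state this, put $\chi(t)=\min\{1,\,2-|t|/T\}$ and
\[
 J(r)=\int_{-2T}^{2T}\big\{\phi_{r\chi}(\gamma,\sigma,u)-\phi(\gamma,u)\big\}\,dt .
\]

\begin{lemma}[Curvature in tubes]\label{lem:tube}
There is $s_0\in(0,s_1]$ such that every admissible pair satisfies
\begin{equation}\label{eq:tube}
 \int_{-T}^T\cR_s(\gamma,u)\,dt\le C\qquad(0<s\le s_0).
\end{equation}
In case {\rm(A)}, let $0<r\le s_0$, and let $\zeta$ be supported in $[-T,T]$ with $\|\zeta\|_{W^{1,\infty}}\le c_0/2$. Then
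\begin{equation}\label{eq:almost}
 \Big|\int\big\{F_r(\gamma,\sigma,u)\cdot\zeta+p\cdot\dot\zeta\big\}\,dt\Big|
 \le C\big(r^2+\|\zeta\|_{H^1}^2+r^{-1}\|\zeta\|_{L^2}^2\big).
\end{equation}
\end{lemma}

\begin{proof}
In case (B), $\cR_s\le C$ pointwise. Assume (A). Choose $r_0\le s_1$ so small that $\|r\chi\sigma y\|_{W^{1,\infty}}\le c_0/2$ for $r\le r_0$ and $|y|\le1$. Insert $\xi=r\chi\sigma y+\zeta$ in \eqref{eq:var} and average against $\rho(y)\,dy$. Since $\rho$ has mean zero,
\begin{equation}\label{eq:avvar}
 \int\big\{\phi_{r\chi}(\gamma+\zeta,\sigma,u)-\phi(\gamma,u)+2p\cdot\dot\zeta\big\}\,dt
 \ge-C\big(r^2+\|\zeta\|_{H^1}^2\big).
\end{equation}
Taking $\zeta=0$ gives $J(r)\ge-Cr^2$.

We now compute $J'$. By \eqref{eq:scale} and \eqref{eq:frozen},
\[
 J'(r)=r\int\chi^2\Big\{-2\av{\Ric(u,u)}\theta_{\gamma,r\chi\sigma}
 +\av{u\cdot\nabla b}\theta_{\gamma,r\chi\sigma}+O(1)\Big\}\,dt .
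\]
The function $\beta(t)=\av{b(\cdot,u)}\theta_{\gamma,r\chi\sigma}$ is bounded by $C$ and is locally Lipschitz on $(-2T,2T)$. By \eqref{eq:kernel} and Lemma~\ref{lem:var},
\[
 \dot\beta=\av{u\cdot\nabla b}\theta_{\gamma,r\chi\sigma}+O\big(1+|\dot\chi|/\chi\big).
\]
Also $\int\chi^2\dot\beta=-2\int\chi\dot\chi\beta=O(1)$. Therefore
\[
 J'(r)=-2r\,m(r)+O(r),\qquad
 m(r)=\int\chi^2\av{\Ric(u,u)+\Lambda^3}\theta_{\gamma,r\chi\sigma}\,dt\ge0 .
\]
Since $J(0^+)=0$ and $J(r)\ge-Cr^2$, integration gives
\begin{equation}\label{eq:J}
 |J(r)|\le Cr^2,\qquad\int_0^rr'\,m(r')\,dr'\le Cr^2\qquad(0<r\le r_0).
\end{equation}

Let $s\le s_0:=r_0/(8\kappa^2)$. By \eqref{eq:J} there is $r\in[4\kappa^2s,8\kappa^2s]$ with $m(r)\le C$. We have $\theta\ge c>0$ on $B_{1/2}$, $r\sigma B_{1/2}\supset B_{2\kappa s}$, and $\chi=1$ on $[-T,T]$. Hence
\[
 \int_{-T}^Ts^{-n}\big(\Ric(u,u)+\Lambda^3\big)\big(B_{2\kappa s}(\gamma)\big)\,dt\le Cm(r)\le C .
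\]
This proves \eqref{eq:tube}.

Finally, \eqref{eq:rough} gives
\[
 \phi_r(\gamma+\zeta,\sigma,u)=\phi_r(\gamma,\sigma,u)+2F_r(\gamma,\sigma,u)\cdot\zeta+O(|\zeta|^2/r).
\]
Insert this in \eqref{eq:avvar} for both $\zeta$ and $-\zeta$, and use $J(r)\le Cr^2$. This yields \eqref{eq:almost}.
\end{proof}

\section{Weak-coefficient stability for the geodesic equation}\label{sec:stab}

We first show that an admissible curve solves the cutoff equation, in integrated form, with a uniformly small error. We decrease $s_0$ so that $2s_0^{1/2}\le\min\{1,c_0/2\}$.

\begin{lemma}[Tail estimate]\label{lem:tail}
For an admissible pair, $0<r\le s_0$ and $-T\le t_1\le t_2\le T$,
\begin{equation}\label{eq:tail}
 \Big|p(t_2)-p(t_1)-\int_{t_1}^{t_2}F_r(\gamma,\sigma,u)\,dt\Big|\le Cr^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Assume (A). Since $\dot p$ and $F_r$ are bounded, we may suppose $t_2-t_1>2r$. Let $\psi$ vanish outside $[t_1,t_2]$, equal $1$ on $[t_1+r,t_2-r]$, and be affine on the two remaining intervals. For a unit vector $e$ take $\zeta=r^{3/2}\psi e$. Then $\|\zeta\|_{W^{1,\infty}}\le2r^{1/2}$, and the right side of \eqref{eq:almost} is $O(r^2)$. Thus
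\[
 \Big|\int(\psi F_r+\dot\psi\,p)\,dt\Big|\le Cr^{1/2}.
\]
Now $\int\dot\psi\,p=p(t_1)-p(t_2)+O(r)$ and $\int\psi F_r=\int_{t_1}^{t_2}F_r+O(r)$, so \eqref{eq:tail} follows.

Assume (B). By \eqref{eq:rough} and Lemma~\ref{lem:var},
\[
 \frac d{dt}G_s(\gamma,\sigma,u)=u\cdot\nabla_xG_s(\gamma,\sigma,u)+O(1),\qquad|G_s|\le C .
\]
By \eqref{eq:E}, also $|E_s(\gamma,\sigma,u)|\le C$. So \eqref{eq:split} gives $\int_{t_1}^{t_2}\partial_sF_s\,dt=O(1)$. Since $g$ is $C^1$, we have $F_s\to\frac12\nabla\phi(\gamma,u)=\dot p$ uniformly as $s\to0$. Integrating over $0<s<r$ bounds the left side of \eqref{eq:tail} by $Cr$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
The $C^{1,1}$ regularity is Lemma~\ref{lem:var}. Put $D=\gamma-\tilde\gamma$, so that $\dot D=u-\tilde u$. Fix $t_0\in[-T,T]$ and set
\[
 \eta=|D(t_0)|+|\dot D(t_0)|+\eps .
\]
Suppose that $0<r\le s_0$ and $\eta\le r^2$, and let $\lambda=1+\log(s_0/r)$. All times below lie in $[-T,T]$. We use repeatedly that
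\begin{equation}\label{eq:sigma}
 |\sigma-\tilde\sigma|+|u-\tilde u|\le C(|D|+|\dot D|+\eps).
\end{equation}

\smallskip
\noindent\emph{Step 1: replacing both forces by one cutoff force.}
By Lemma~\ref{lem:tail},
\[
 (p-\tilde p)(t)=(p-\tilde p)(t_0)
 +\int_{t_0}^t\big\{F_r(\gamma,\sigma,u)-\tilde F_r(\tilde\gamma,\tilde\sigma,\tilde u)\big\}\,dt'+\omega(t),
\]
where $\omega(t_0)=0$ and $|\omega|\le Cr^{1/2}$. By \eqref{eq:rough}, \eqref{eq:weak}, \eqref{eq:sigma} and $\eps\le r^2$,
\begin{equation}\label{eq:step1}
 \frac d{dt}(p-\tilde p-\omega)=F_r(\gamma,\sigma,u)-F_r(\tilde\gamma,\sigma,u)+O(|D|+|\dot D|+r).
\end{equation}
The two forces on the right now differ only in their position argument.

\smallskip
\noindent\emph{Step 2: the estimate at fixed cutoff.}
For a function $\Phi(x,\sigma,u)$ write
\[
 [\Phi](t)=\Phi(\gamma,\sigma,u)-\Phi(\tilde\gamma,\sigma,u).
\]
Let $r\le s\le s_0$. By \eqref{eq:rough}, we have $|[G_s]|+|[\nabla_{\sigma,u}G_s]|\le C|D|/s$. Differentiate $[G_s]$ in time. The derivatives $\dot\sigma$ and $\dot u$ are bounded, and replacing $\dot{\tilde\gamma}=\tilde u$ by $u$ costs $O(|\dot D|/s)$. Hence
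\[
 \frac d{dt}[G_s]=[u\cdot\nabla_xG_s]+O\big((|D|+|\dot D|)/s\big).
\]

Write $\cR_s=\cR_s(\gamma,u)$ and $\tilde\cR_s=\tilde\cR_s(\tilde\gamma,\tilde u)$. We claim that
\begin{equation}\label{eq:Ediff}
 |[E_s]|\le\frac Cs\Big((\cR_s+\tilde\cR_s)|D|+|\dot D|\Big).
\end{equation}
If $|D|\le s$, this follows from the gradient bound in \eqref{eq:E} with $z=\gamma$, applied on the segment from $\gamma$ to $\tilde\gamma$.

If $|D|>s$, we estimate the two terms separately. By \eqref{eq:E}, $|E_s(\gamma,\sigma,u)|\le C\cR_s$. By \eqref{eq:rough}, \eqref{eq:sigma}, \eqref{eq:weak}, and \eqref{eq:E} for $\tilde g$,
\begin{align*}
 |E_s(\tilde\gamma,\sigma,u)|
 &\le|\tilde E_s(\tilde\gamma,\tilde\sigma,\tilde u)|+C\eps/s^2+C(|D|+|\dot D|+\eps)/s\\
 &\le C\tilde\cR_s+C(|D|+|\dot D|)/s .
\end{align*}
Here we used $\eps\le s^2$ and $\tilde\cR_s\ge1$. Since $1<|D|/s$, the claim follows. Note that the Ricci tensor of each metric is used only in the direction of its own curve.

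Now integrate \eqref{eq:split} over $r\le s\le s_0$, and define
\[
 H=\int_r^{s_0}[G_s]\,ds,\qquad\ell=\int_r^{s_0}(\cR_s+\tilde\cR_s)\,\frac{ds}s .
\]
The function $H$ is Lipschitz in $t$, and $|[F_{s_0}]|\le C|D|$. We obtain
\begin{equation}\label{eq:step2}
 \big|[F_r]+\dot H\big|\le C\big((\lambda+\ell)|D|+\lambda|\dot D|\big),\qquad
 |H|\le C\lambda|D|,\qquad\int_{-T}^T\ell\,dt\le C\lambda .
\end{equation}
The last inequality is Lemma~\ref{lem:tube}, applied to each pair.

\smallskip
\noindent\emph{Step 3: removal of the cutoff.}
Define the Lipschitz functions
\[
 W=p-\tilde p-\omega+H,\qquad N=\lambda|D|+|W|+r^{1/2}.
\]
Since $\dot D=g^{-1}(\gamma)p-\tilde g^{-1}(\tilde\gamma)\tilde p$,
\[
 |\dot D|\le C\big(|p-\tilde p|+|D|+\eps\big)\le CN .
\]
By \eqref{eq:step1} and \eqref{eq:step2},
\[
 |\dot W|\le C\big((\lambda+\ell)|D|+\lambda|\dot D|+r\big)\le C(\lambda+\ell/\lambda)N .
\]
Hence $|\dot N|\le C_1(\lambda+\ell/\lambda)N$ almost everywhere. Moreover,
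\[
 N(t_0)\le C\lambda\eta+r^{1/2}\le Cr^{1/2},\qquad\int_{-T}^T\ell/\lambda\,dt\le C .
\]
Gronwall's inequality, forward and backward in time, gives
\[
 |D(t)|+|\dot D(t)|\le CN(t)\le Cr^{1/2}e^{C_1\lambda|t-t_0|}\le Cr^{1/4}
 \qquad\text{for }|t-t_0|\le t_*:=\frac1{4C_1}.
\]

If $0<\eta\le s_0^2$, take $r=\eta^{1/2}$. If $\eta=0$, let $r\to0$. If $\eta>s_0^2$, use that $D$ and $\dot D$ are bounded. In every case, since $\eps\le\eta\le C$,
\[
 |D(t)|+|\dot D(t)|+\eps\le C\eta^{1/8}\qquad\text{for }|t-t_0|\le t_* .
\]
Starting from $t_0=0$ and iterating $k=\lceil T/t_*\rceil$ times in each direction gives \eqref{eq:stab} with $\alpha=8^{-k}$. The assertion about sequences follows, because \eqref{eq:stab} makes $\gamma_j$ a Cauchy sequence.
\end{proof}

\section{The global statements}\label{sec:global}

\subsection{Nonbranching}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Z$ be the set of interior points $t$ of $I_1\cap I_2$ at which $\dot\gamma_1(t)=\dot\gamma_2(t)$ in $TM$. It is nonempty by assumption, and relatively closed by Remark~\ref{rem:LLS}.

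Let $t\in Z$. Choose a chart centred at $\gamma_1(t)$ whose image contains $\overline B_2$. For small $T$, both curves are defined on $[t-2T,t+2T]$ and map this interval into $B_1$. Their restrictions are maximizers, also among curves in $B_2$. Apply Definition~\ref{def:ric} to vector fields that are constant in the chart. It shows that, for large $\Lambda$, both pairs $(g,\gamma_i(t+\cdot))$ are admissible of type (A). The right side of \eqref{eq:stab} vanishes, so the curves coincide on $[t-T,t+T]$.

Thus $Z$ is open, and it is the whole interior of $I_1\cap I_2$. The curves agree at the endpoints by continuity. Two maximizers that share a nontrivial segment are tangent at its interior points, so there is no branching in either direction.

For the last assertion, let $\gamma:[0,L]\to M$ be a timelike maximizer and let $0\le t_1<t_2<L$. Let $\gamma'$ be any maximizer from $\gamma(t_1)$ to $\gamma(t_2)$. It has length $t_2-t_1$, so we may parametrize it on $[t_1,t_2]$. Following $\gamma'$ and then $\gamma|_{[t_2,L]}$ gives a curve of length $L-t_1$, hence a maximizer. This curve agrees with $\gamma$ on $[t_2,L]$, and therefore on $[t_1,L]$. The case $0<t_1<t_2=L$ is symmetric.
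\end{proof}

\begin{remark}[Weights]
Theorem~\ref{thm:main} remains true if $\Ric$ is replaced in Definition~\ref{def:ric} by the Bakry--\'Emery tensor $\Ric+\operatorname{Hess}f$, with $f$ locally Lipschitz. Indeed,
\[
 \operatorname{Hess}f(u,u)=u\cdot\nabla(u\cdot\nabla f)+O(1).
\]
So \eqref{eq:id} holds for the weighted tensor after adding $2u\cdot\nabla f$ to $b$. Curvature enters the proof only through \eqref{eq:id} and the lower bound, and both curves have the same metric and weight.
\end{remark}

\subsection{Bounded Ricci curvature}

\begin{proof}[Proof of Corollary~\ref{cor:ivp}]
In case (i), Peano's theorem gives a solution, and every solution preserves $g(\dot\gamma,\dot\gamma)=-1$. Two solutions that are tangent at some time form, near that time, admissible pairs of type (B). The open-and-closed argument above proves uniqueness.

For (ii), work in a chart and let $g_\delta$ be a standard mollification of $g$. It is Lorentzian for small $\delta$, and its Lipschitz constant is bounded. By \eqref{eq:ric}, $\Ric[g]$ is a bounded function plus a linear combination of terms $\partial(g^{-1}\partial g)$. Freezing $g^{-1}$ at the point of evaluation, as in Lemma~\ref{lem:adapted}, gives
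\[
 \big(\partial(g^{-1}\partial g)\big)_\delta=g^{-1}\partial\partial g_\delta+O(1)
 =\partial(g_\delta^{-1}\partial g_\delta)+O(1).
\]
The second equality uses $|g_\delta^{-1}-g^{-1}|\le C\delta$ and $|\partial^2g_\delta|\le C/\delta$. Hence $\Ric[g_\delta]=(\Ric[g])_\delta+O(1)$ is uniformly bounded.

Now let $g_j$ and $v_j$ be any sequences as in (ii). The Christoffel symbols are uniformly bounded. For large $j$, the geodesics therefore exist on a common interval $[-2T,2T]$, stay in a small coordinate ball, and have bounded velocity. They form admissible pairs of type (B) with one constant $\Lambda$. By Theorem~\ref{thm:stab} they converge in $C^1([-T,T])$. Interlacing two such sequences shows that the germ of the limit does not depend on the choice.

Finally, a $g$-maximizer with velocity $v$ at an interior point forms, near that point, an admissible pair of type (A). Comparing it with the $g_j$-geodesics in \eqref{eq:stab} identifies it with the limit.
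\end{proof}

\subsection{The role of maximality}

Under a one-sided Ricci bound, timelike geodesics that are not assumed to maximize can branch. On $\R^4$, with coordinates $(w,z,x)$ and $x=|x|(\cos\varphi,\sin\varphi)\in\R^2$, consider the $C^1$ metric
\[
 g=-2\,dw\,dz-2V(x)\,dw^2+|dx|^2,\qquad V=|x|^{3/2}\big(1+\tfrac65\cos2\varphi\big).
\]
Its Ricci tensor is $\Delta V\,dw^2$, and
\[
 \Delta V=|x|^{-1/2}\big(\tfrac94-\tfrac{21}{10}\cos2\varphi\big)\ge0 .
\]
Thus the strong energy condition holds. The unit timelike geodesics with $w=t$ are given by
\[
 \ddot x=-\nabla V(x),\qquad\dot z=\tfrac12(1+|\dot x|^2)-V(x).
\]
On the $x_2$-axis, $V=-\frac15|x_2|^{3/2}$ and $\partial_1V=0$. Hence both
\[
 x(t)=0\qquad\text{and}\qquad x(t)=\big(0,\ \max\{t,0\}^4/1600\big)
\]
are solutions, and they branch at $t=0$. So maximality cannot be omitted from (A), and the two-sided bound in (B) cannot be replaced by a lower bound.

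\begin{thebibliography}{99}

\bibitem{BMS} J.~M. Ball, J.~E. Marsden and M.~Slemrod, \emph{Controllability for distributed bilinear systems}, SIAM J. Control Optim. \textbf{20} (1982).

\bibitem{BGP} F.~Bouchut, F.~Golse and C.~Pallard, \emph{Nonresonant smoothing for coupled wave + transport equations and the Vlasov--Maxwell system}, Rev. Mat. Iberoam. \textbf{20} (2004).

\bibitem{BC} M.~Braun and M.~Calisti, \emph{Timelike Ricci bounds for low regularity spacetimes by optimal transport}, Commun. Contemp. Math. \textbf{26} (2024).

\bibitem{BGMOS} M.~Braun, N.~Gigli, R.~J. McCann, A.~Ohanyan and C.~S\"amann, \emph{An elliptic proof of the splitting theorems from Lorentzian geometry}, preprint (2024).

\bibitem{BSC} M.~Braun and M.~S\'alamo Candal, \emph{Comparison theory for Lipschitz spacetimes}, preprint (2026).

\bibitem{Bur} G.~A. Burnett, \emph{The high-frequency limit in general relativity}, J. Math. Phys. \textbf{30} (1989).

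\bibitem{CM} F.~Cavalletti and A.~Mondino, \emph{Optimal transport in Lorentzian synthetic spaces, synthetic timelike Ricci curvature lower bounds and applications}, Camb. J. Math. \textbf{12} (2024).

\bibitem{CN} T.~H. Colding and A.~Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. \textbf{176} (2012).

\bibitem{Deng} Q.~Deng, \emph{H\"older continuity of tangent cones in $\mathsf{RCD}(K,N)$ spaces and applications to nonbranching}, Geom. Topol. \textbf{29} (2025).

\bibitem{GT} R.~Geroch and J.~Traschen, \emph{Strings and other distributional sources in general relativity}, Phys. Rev. D \textbf{36} (1987).

\bibitem{GS} R.~T. Glassey and W.~A. Strauss, \emph{Singularity formation in a collisionless plasma could occur only at high velocities}, Arch. Ration. Mech. Anal. \textbf{92} (1986).

\bibitem{GL} M.~Graf and E.~Ling, \emph{Maximizers in Lipschitz spacetimes are either timelike or null}, Classical Quantum Gravity \textbf{35} (2018).

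\bibitem{HW} P.~Hartman and A.~Wintner, \emph{On the problems of geodesics in the small}, Amer. J. Math. \textbf{73} (1951).

\bibitem{JM} P.-E. Jabin and N.~Masmoudi, \emph{DiPerna--Lions flow for relativistic particles in an electromagnetic field}, Arch. Ration. Mech. Anal. \textbf{217} (2015); arXiv:1205.5244.

\bibitem{KOSS} M.~Kunzinger, A.~Ohanyan, B.~Schinnerl and R.~Steinbauer, \emph{The Hawking--Penrose singularity theorem for $C^1$-Lorentzian metrics}, Comm. Math. Phys. \textbf{391} (2022).

\bibitem{LLS} C.~Lange, A.~Lytchak and C.~S\"amann, \emph{Lorentz meets Lipschitz}, Adv. Theor. Math. Phys. \textbf{25} (2021).

\bibitem{MR} A.~Mondino and V.~Ryborz, \emph{On the equivalence of distributional and synthetic Ricci curvature lower bounds}, J. Funct. Anal. (2025).

\bibitem{PSSS} J.~Podolsk\'y, C.~S\"amann, R.~Steinbauer and R.~\v{S}varc, \emph{The global existence, uniqueness and $C^1$-regularity of geodesics in nonexpanding impulsive gravitational waves}, Classical Quantum Gravity \textbf{32} (2015).

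\bibitem{RS} T.~Rajala and K.-T. Sturm, \emph{Non-branching geodesics and optimal maps in strong $CD(K,\infty)$-spaces}, Calc. Var. Partial Differential Equations \textbf{50} (2014).

\bibitem{RT} M.~Reintjes and B.~Temple, \emph{On weak solutions to the geodesic equation in the presence of curvature bounds}, J. Differential Equations (2024).

\bibitem{SS} C.~S\"amann and R.~Steinbauer, \emph{On geodesics in low regularity}, J. Phys. Conf. Ser. \textbf{968} (2018).

\bibitem{Yu} C.~Yu, \emph{Global finite-energy weak solutions to the Navier--Stokes--Maxwell in 1D}, arXiv:2609.24960 (2026).

\end{thebibliography}

\end{document}
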